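\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}

\numberwithin{equation}{section}
\newcommand{\subsec}[1]{\setcounter{subsection}{\value{equation}}\subsection{#1}\setcounter{equation}{\value{subsection}}}
\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{construction}[equation]{Construction}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Fq}{\mathbb{F}}
\newcommand{\GG}{\mathbf{G}}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\SL}{\mathbf{SL}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Hm}{\mathcal{H}}
\newcommand{\Nm}{\mathcal{N}}
\newcommand{\Am}{\mathcal{A}}
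\newcommand{\Ho}{\mathrm{H}}
\newcommand{\Ga}{\Gamma}
\newcommand{\Om}{\Omega}
\newcommand{\kbar}{\bar k}
\newcommand{\ov}{\overline}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\nr}{\mathrm{nr}}
\newcommand{\BM}{\mathrm{BM}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Coind}{Coind}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\PSL}{PSL}

\title[Real approximation and the Hasse principle]
{Real approximation, the Hasse principle,\\ and inverse Galois problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Real Galois cohomology, real approximation, homogeneous space,
Brauer--Manin obstruction, Shafarevich's conjecture}
\subjclass{Primary: 11E72, 12F12, 14G12}

\begin{document}

\begin{abstract}
We show that local conditions on the rational points of a homogeneous space
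with finite stabilizers over a number field can be enforced
by extending the stabilizer by a solvable group.
We deduce two implications between open problems.
First, if every real Galois cohomology class of every finite $\Q$-group comes from $\Q$,
then the absolute Galois group of $\Q^\ab$ is free, as conjectured by Shafarevich.
Second, if the Brauer--Manin obstruction is the only obstruction to the existence of
rational points on such homogeneous spaces, then it is also the only obstruction
to weak approximation, and the inverse Galois problem has a positive answer.
\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

Throughout the article, $k$ is a number field, $\kbar$ is an algebraic closure of $k$,
and $\Ga=\Gal(\kbar/k)$.
A finite $k$-group is a finite group, not necessarily abelian,
with a continuous action of $\Ga$.
Unless the contrary is stated, a {\em homogeneous space} is a homogeneous space
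of $\SL_n$ over $k$, for some $n$, with finite geometric stabilizers.

\subsec{}
Borovoi and Timashev \cite{BT} gave a combinatorial description of $\Ho^1(\R,\GG)$
for a connected reductive $\R$-group $\GG$.
One use of such a description is the study of Galois cohomology over number fields
\cite{Borovoi-Memoir}, where the real cohomology sets enter through the localization map
\begin{equation}\label{e:loc}
\Ho^1(k,\GG)\longrightarrow\prod_{v\ \text{real}}\Ho^1(k_v,\GG).
\end{equation}
When the linear $k$-group $\GG$ is connected, this map is surjective; see \cite[Section 6.5]{PR}.
Whether it is surjective for every {\em finite} $k$-group $\GG$
is the open problem of {\em real approximation}.
Equivalently, one asks whether the $k$-points of $\SL_n/\GG$ are dense in its real points;
see Harari, Nguyen, and Lucchini Arteche \cite[Questions 1.1 and 1.2]{HLL}.

Lucchini Arteche \cite{LA} proved that there is no Brauer--Manin obstruction to real approximation.
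Together with a recent theorem of Demeio \cite{Demeio},
this gives a positive answer for solvable $\GG$.
By \cite[Theorem 4.1]{HLL}, the answer is also positive, with no solvability assumption,
when $\Ga$ acts on $\GG$ through a $2$-group.
Since the question concerns only elements of order two,
one might expect that it can always be reduced to solvable groups.
Our first result shows that it is at least as hard as a central conjecture of inverse Galois theory.

Let $\infty$ be a real place of $k$, and consider the following assertion.
\begin{itemize}
\item[(RA)] For every finite $k$-group $\FF$, the map
$\Ho^1(k,\FF)\to\Ho^1(k_\infty,\FF)$ is surjective.
\end{itemize}

\begin{theorem}\label{t:A}
Assume {\rm(RA)}. Then:
\begin{enumerate}
\item[\rm(i)] The absolute Galois group of the maximal abelian extension $k^\ab$ of $k$
is a free profinite group of countable rank.
\item[\rm(ii)] Every finite simple group is a Galois group over some quadratic extension of $k$,
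and every finite group is a Galois group over some multiquadratic extension of $k$.
\item[\rm(iii)] The group $\PSL_2(\Fq_q)$ is a Galois group over $k$
for every prime power $q\equiv3\pmod 4$.
\end{enumerate}
\end{theorem}

For $k=\Q$, assertion (i) is Shafarevich's conjecture.
Iwasawa \cite{Iwasawa} proved its prosolvable analogue.

\subsec{}
For a homogeneous space $X$, let $X^\BM\subseteq\prod_u X(k_u)$ be the set of families of
local points that are orthogonal to the unramified Brauer group $\Br_\nr X$.
A conjecture of Colliot-Th\'el\`ene (see \cite[Section 3]{CT}) predicts the following two assertions.
\begin{itemize}
\item[(HP)] Every homogeneous space $X$ with $X^\BM\neq\varnothing$ has a $k$-point.
\item[(WA)] For every homogeneous space $X$, the set $X(k)$ is dense in $X^\BM$.
\end{itemize}
They are known for abelian stabilizers (Borovoi \cite{Borovoi96}),
for supersolvable stabilizers (Harpaz and Wittenberg \cite{HW}),
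and for solvable stabilizers (Demeio \cite{Demeio}).
Demarche and Lucchini Arteche \cite{DLA} reduced the conjecture for
homogeneous spaces of arbitrary connected linear groups to the case considered here.

Ekedahl and Colliot-Th\'el\`ene observed that approximation at finite places
solves the inverse Galois problem; see \cite[Chapter 3]{Serre-Topics} and \cite{Harari}.
Assertion (HP) looks much weaker than (WA).
In Galois-theoretic terms it asks for just one solution of an embedding problem,
which need not be surjective and is subject to no local condition.
Our second result is that it is not weaker.

\begin{theorem}\label{t:B}
Over any number field $k$, assertions {\rm(HP)} and {\rm(WA)} are equivalent.
In particular, {\rm(HP)} implies that every finite group is a Galois group over $k$.
\end{theorem}

We neither prove nor disprove (RA) and (HP).
Theorem \ref{t:B} is a consequence of the following unconditional result,
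which turns any single approximation problem into a problem of existence of a rational point.

\begin{theorem}\label{t:C}
Let $X$ be a homogeneous space with geometric stabilizer $F$, let $(x_u)\in X^\BM$,
and let $S$ be a finite set of places of $k$.
There exists a homogeneous space $X'$, whose geometric stabilizer is an extension of $F$
by a solvable group, such that:
\begin{enumerate}
\item[\rm(i)] $(X')^\BM\ne\varnothing$;
\item[\rm(ii)] if $X'(k)\neq\varnothing$, then $(x_v)_{v\in S}$ lies in the closure
of $X(k)$ in $\prod_{v\in S}X(k_v)$.
\end{enumerate}
\end{theorem}

\subsec{}
The main tool is an extension of a given group by a $p$-group
that admits only one local behaviour at a chosen finite place.
It was suggested by two known phenomena.
One is that prosolvable subgroups of free profinite products tend to be conjugate into a factor;
see Pop \cite{Pop}.
The other is an argument of Serre, reported in \cite{KM},
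that excludes unwanted complex conjugations by passing to a group extension.
Our treatment of real places in Section \ref{s:real} is a relative of that argument.
Neither result is used in the proofs.

The article is organized as follows.
Section \ref{s:ext} recalls the dictionary between homogeneous spaces and extensions of $\Ga$.
Section \ref{s:p} contains the main construction.
In Section \ref{s:patch} we use it to show that (RA) allows one
to patch cohomology classes over quadratic extensions.
Theorem \ref{t:A}(i) and (ii) are proved in Section \ref{s:Shaf}.
In Sections \ref{s:finite} and \ref{s:real} we control the Brauer--Manin obstruction
and prove Theorems \ref{t:C} and \ref{t:B}.
Section \ref{s:ex} is devoted to examples, among them Theorem \ref{t:A}(iii).
The classification of finite simple groups enters only in Section \ref{s:Shaf},
through two quoted theorems.

\subsec{Notation and conventions}
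\begin{itemize}
\item Homomorphisms and cocycles of profinite groups are continuous.
\item $\Ga_K$ is the absolute Galois group of a field $K$.
\item For each place $u$ of $k$ we choose a place of $\kbar$ above it.
      Then $\Ga_u\subset\Ga$ is its decomposition group, identified with $\Ga_{k_u}$.
\item $q_u$ is the order of the residue field at a finite place $u$.
\item $\mu_p$ is the $\Ga$-module of $p$-th roots of unity, written additively.
\item $\xi_v$ is the localization of a cohomology class $\xi$ at a place $v$.
\item $\mathrm{R}_{K/k}$ denotes the Weil restriction.
\end{itemize}

\section{Extensions and homogeneous spaces}
\label{s:ext}

\begin{definition}
An {\em extension} is an exact sequence of profinite groups
\[1\to F\to\E\to\Ga\to1\]
with finite $F$. We write $\bar x\in\Ga$ for the image of $x\in\E$.
A {\em covering} $\E'\to\E$ is a surjective homomorphism of extensions over $\Ga$.
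A {\em section} of $\E$ over a closed subgroup $Z\subseteq\Ga$
(resp.\ over a field $K\supseteq k$) is a homomorphism to $\E$
lifting the inclusion of $Z$ (resp.\ the map $\Ga_K\to\Ga$).
Two sections are {\em equivalent} if they are conjugate by an element of $F$.
\end{definition}

A section $s$ over $k$ makes $F$ into a finite $k$-group $\FF$, by conjugation.
The map $z\mapsto z\cdot s$ on cocycles then identifies $\Ho^1(K,\FF)$
with the set of equivalence classes of sections over $K$.
Every finite $k$-group arises in this way, from $\E=F\rtimes\Ga$.

\subsec{}\label{ss:level}
Every sufficiently small open normal subgroup $\Nm\subseteq\E$ satisfies $\Nm\cap F=1$.
Such a subgroup commutes with $F$ and maps isomorphically onto $\Ga_L$
for a finite Galois extension $L/k$.
The inverse map is a section $s_0\colon\Ga_L\to\Nm$.
With $E=\E/\Nm$ we have $\E=E\times_{\Gal(L/k)}\Ga$.
If a finite place $u$ is unramified in $L$,
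then any lift to $E$ of the Frobenius element at $u$ defines a section over $k_u$.

\subsec{}\label{ss:dict}
Let $X$ be a homogeneous space.
Its \'etale fundamental group is an extension $\E$, in which $F$ is the geometric stabilizer.
We use the following standard facts; see \cite{DLA}, \cite{HW}, \cite{PS}, and \cite{CTS}.
\begin{enumerate}
\item[(a)] For any field $K\supseteq k$, the $\SL_n(K)$-orbits in $X(K)$
correspond bijectively to the equivalence classes of sections of $\E$ over $K$.
For $K=k_u$ the orbits are open.
\item[(b)] Every extension comes from a homogeneous space.
(Embed $E$ into $\SL_n(k)$, and twist $\SL_n/F$ by the right action of $E/F=\Gal(L/k)$.)
\item[(c)] We have $\Br X=\Ho^2(\E,\kbar^\times)$.
The value of $\beta\in\Br X$ at a point with section $s$ is $s^*\beta$.
\item[(d)] A class $\beta$ lies in $\Br_\nr X$ if and only if $s^*\beta\in\Br K$
is unramified over $k$ for every finitely generated field $K/k$ and every section $s$ over $K$.
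\item[(e)] The group $\Br_\nr X$ is finite modulo constants.
Hence for every sufficiently large finite set of places $T$,
membership in $X^\BM$ depends only on the components at the places in $T$.
\end{enumerate}
In view of (d), we write $\Br_\nr\E$ for $\Br_\nr X$.
A {\em Brauer--Manin family} for $\E$ is a family of sections $s_u$ over $k_u$,
one for each place $u$, such that $\sum_u\inv_u s_u^*\beta=0$ for all $\beta\in\Br_\nr\E$.

\begin{theorem}[Lucchini Arteche {\cite[Section 6]{LA}}]\label{t:LA}
Let $\FF\subset\SL_n$ be a finite subgroup defined over a number field $L$.
Let $w$ be a finite place of $L$ that does not divide the order of $\FF$
and is unramified in the splitting field of $\FF$.
Then every element of $\Br_\nr(\SL_n/\FF)$ is constant on the $L_w$-points of $\SL_n/\FF$.
\end{theorem}

\section{A covering with kernel a $p$-group}
\label{s:p}

\subsec{}\label{ss:data}
Let $\E$ be an extension, and let $\Hm\subseteq\E$ be an open subgroup with $\Hm\cap F=1$.
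Its image in $\Ga$ is $\Ga_{k_1}$ for a finite extension $k_1/k$. Put
\[\Om=\E/\Hm,\qquad \ov\Om=\Ga/\Ga_{k_1}.\]
By a {\em fibre} we mean a fibre of the map $\Om\to\ov\Om$.
The group $F$ acts simply transitively on each fibre.
The fibre $F\Hm/\Hm$ is called the {\em base fibre}.

Choose an odd prime $p>\#\Om$, an element $a\in k_1^\times$, and an integer $e\ge1$.
Consider the $\E$-modules
\[M=\Map(\Om,\mu_p),\qquad \ov M=\Map(\ov\Om,\mu_p),\]
and the map $\pi\colon M\to\ov M$ of summation over the fibres.
Since $p\nmid\#F$, the map $\pi$ has an equivariant right inverse.
Let $\Delta$ be the image of $\E$ in $\Aut M$.
Its order divides $(\#\Om)!\,(p-1)$. Hence $M$ is the unique Sylow $p$-subgroup of the finite group
\[W=M\rtimes\Delta.\]
A subgroup of order $p$ of $W$ is called {\em bad}
if it is generated by an element of $M$ that is nonzero at two points of one fibre.
Conjugates of bad subgroups are bad.

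\begin{construction}\label{c:main}
By Shapiro's lemma, $\Ho^1(\Ga,\ov M)=k_1^\times/k_1^{\times p}$.
Let $\theta\colon\Ga\to\ov M$ be a cocycle representing $a$. We put
\[\E^1=\big\{(m,x)\in M\rtimes\E\ \big|\ \pi(m)=\theta(\bar x)\big\}.\]
This is a covering of $\E$ with kernel $\ker\pi$.
It comes with an obvious homomorphism $\rho\colon\E^1\to W$.

For each bad subgroup $C$, choose an extension
$0\to\Z/p^e\to\Z/p^{e+1}\to C\to0$. Put
\[N=\prod_{C\ \text{bad}}\Coind_C^W\Z/p^e.\]
The chosen extensions define an element of
$\prod_C\Ho^2(C,\Z/p^e)=\Ho^2(W,N)$, and hence a group extension $1\to N\to W'\to W\to1$.
We put
\[\E'=\E^1\times_W W'.\]
Then $\E'\to\E$ is a covering whose kernel $P$ is a finite $p$-group.
\end{construction}

\begin{lemma}\label{l:W}\
\begin{enumerate}
\item[\rm(i)] If a subgroup $B\subseteq W$ contains no bad subgroup,
then $W'\to W$ splits over $B$, and the splitting is unique up to conjugation by $N$.
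\item[\rm(ii)] If a homomorphism $h\colon Z\to W$ lifts to $W'$ and $C$ is bad,
then the homomorphism $h^{-1}(C)\to C$ lifts to $\Z/p^{e+1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (i), the group $B$ acts freely on $W/C$ for each bad $C$.
Therefore $N$ is an induced $B$-module, and $\Ho^1(B,N)=\Ho^2(B,N)=0$.
Assertion (ii) holds because the Shapiro isomorphism is given by
restriction to $C$ followed by a $C$-equivariant map $\Coind_C^W\Z/p^e\to\Z/p^e$.
\end{proof}

The next proposition says that $\E'$ has very few local sections.

\begin{proposition}\label{p:force}
Let $v\nmid p$ be a finite place of $k$ with $\Ga_v\subseteq\Ga_{k_1}$,
and let $v_1$ be the place of $k_1$ below the chosen place of $\kbar$.
Assume that the valuation of $a$ at $v_1$ is prime to $p$ and that $p^{e}\ge q_v^{\#W}$.
Then the image in $\E$ of any section of $\E'$ over $k_v$
is equivalent to the unique section over $k_v$ with values in $\Hm$.
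\end{proposition}

\begin{proof}
Let $t=(m,s)$ be the image of the given section in $\E^1$, and put $h=\rho\circ t$.
Let $I\subset\Ga_v$ be the inertia group, and let $I_0\subseteq I$
be the kernel of the composite of $h|_I$ with $W\to\Delta$.
The index $[I:I_0]$ is prime to $p$.
The group
\[C=h(I)\cap M=m(I_0)\]
is normal in $h(\Ga_v)$, and it is the Sylow $p$-subgroup of $h(I)$.
It is cyclic because $v\nmid p$.
On $I_0$, the sum of the values of $m$ over the base fibre is the Kummer character of $a$.
This character is nontrivial by the assumption on $a$.
Thus $C$ has order $p$, and a generator $m_0$ of $C$ is not identically zero on the base fibre.

Suppose that $C$ is bad.
The group $h^{-1}(C)$ is the absolute Galois group of an extension $K/k_v$ of degree at most $\#W$,
and its inertia subgroup $I\cap h^{-1}(C)$ maps onto $C$.
By Lemma \ref{l:W}(ii), the field $K$ has a totally ramified cyclic extension of degree $p^{e+1}$.
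This extension is tame, so $p^{e+1}$ divides the order of the multiplicative group
of the residue field of $K$. This contradicts the choice of $e$.

Hence $m_0$ is nonzero at exactly one point $f\Hm$ of the base fibre, where $f\in F$.
The group $s(\Ga_v)$ preserves both the subgroup $C$ and the base fibre, so it fixes $f\Hm$.
In other words, $f^{-1}s f$ takes values in $\Hm$.
\end{proof}

\subsec{}\label{ss:lift}
We now produce sections of $\E'$.
Let $s$ be a section of $\E$ over a closed subgroup $Z\subseteq\Ga$,
and let $Z$ act on $\Om$ and $M$ through $s$.
The lifts of $s$ to $\E^1$ are the maps $(m,s)$,
where $m\colon Z\to M$ is a cocycle with $\pi\circ m=\theta|_Z$.
Since $\pi$ has an equivariant right inverse, these lifts, taken up to conjugation by $\ker\pi$,
correspond bijectively to the classes $[m]\in\Ho^1(Z,M)$ that map to $[\theta|_Z]$.

We call a $Z$-stable subset $J\subseteq\Om$ {\em admissible} for $s$
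if it maps bijectively onto its image $\ov J\subseteq\ov\Om$, and
$[\theta|_Z]$ lies in the direct summand $\Ho^1(Z,\Map(\ov J,\mu_p))$ of $\Ho^1(Z,\ov M)$.
In this case there is exactly one class $[m]$ as above in the direct summand $\Ho^1(Z,\Map(J,\mu_p))$.
Let $t=(m,s)$ be a corresponding lift, and put $B=\rho(t(Z))$.
Then $B\cap M=m(Z_0)$, where $Z_0\subseteq Z$ is the subgroup acting trivially on $M$.
Coboundaries vanish on $Z_0$, so all elements of $B\cap M$ are supported on $J$.
Thus $B$ contains no bad subgroup.
Composing $\rho\circ t$ with a splitting of $W'$ over $B$, we obtain a section of $\E'$ lifting $s$.
We denote it by $s^J$.

\begin{lemma}\label{l:sJ}
The section $s^J$ is well defined up to conjugation by $P$. Up to such conjugation:
\begin{enumerate}
\item[\rm(i)] its formation commutes with restriction to closed subgroups of $Z$;
\item[\rm(ii)] $s^{J'}=s^J$ whenever $J'\subseteq J$ are both admissible;
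\item[\rm(iii)] the conjugate of $s^J$ by an element of $\E'$ lying over $x\in\E$
is the section $(xsx^{-1})^{xJ}$ over $\bar xZ\bar x^{-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The corresponding statements for $t$ follow from the uniqueness of the class $[m]$.
They pass to $s^J$ by the uniqueness of the splitting in Lemma \ref{l:W}(i).
\end{proof}

\section{Patching over quadratic extensions}
\label{s:patch}

\begin{theorem}\label{t:rigid}
Let $\FF$ be a finite $k$-group, and let $S$ be a finite set of finite places of $k$.
There exists a surjective homomorphism of finite $k$-groups $\FF'\to\FF$,
whose kernel is a $p$-group, such that the map $\Ho^1(k_v,\FF')\to\Ho^1(k_v,\FF)$
is trivial for every $v\in S$ and surjective for every real place $v$.
\end{theorem}

\begin{proof}
Let $\E=F\rtimes\Ga$, with its canonical section $s$, and take $\Hm=s(\Ga)$, so that $k_1=k$.
Choose an odd prime $p>\#F$ lying under no place of $S$,
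an element $a\in k^\times$ of valuation $1$ at all places of $S$, and a large integer $e$.
Let $\E'$ be given by Construction \ref{c:main}.
The one-point set $J=\{\Hm\}$ is admissible for $s$.
The section $s^J$ makes the kernel of $\E'\to\Ga$ into a finite $k$-group $\FF'$
that maps onto $\FF$.
The assertion for $v\in S$ is Proposition \ref{p:force}.
The assertion for real $v$ holds because $P$ has odd order,
so that every involution in $\E$ lifts to an involution in $\E'$.
\end{proof}

\begin{corollary}\label{c:RA+}
Assume {\rm(RA)}. Let $s$ be a section of an extension $\E$ over $k$,
let $s_\infty$ be a section over $k_\infty$, and let $S$ be a finite set of finite places.
Then there is a section over $k$ that is equivalent to $s_\infty$ over $k_\infty$
and to $s$ over $k_v$ for all $v\in S$.
\end{corollary}

\begin{proof}
Let $\FF$ be the $k$-group defined by $s$, and let $\FF'$ be as in Theorem \ref{t:rigid}.
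Lift the class of $s_\infty$ to $\Ho^1(k_\infty,\FF')$, and then, by (RA), to $\Ho^1(k,\FF')$.
The image of this lift in $\Ho^1(k,\FF)$ has the required properties.
\end{proof}

\begin{lemma}\label{l:two}
Assume {\rm(RA)}. Let $\FF$ be a finite $k$-group, let $\xi_1,\xi_2\in\Ho^1(k,\FF)$,
and let $S$ be a finite set of finite places.
There exist a quadratic field extension $k'/k$ and a class $\xi\in\Ho^1(k',\FF)$
such that every $v\in S$ splits in $k'$ into two places $v_1,v_2$
with $\xi_{v_1}=(\xi_1)_v$ and $\xi_{v_2}=(\xi_2)_v$.
\end{lemma}

\begin{proof}
Represent $\xi_1,\xi_2$ by sections $s_1,s_2$ of $\E=F\rtimes\Ga$. Consider the extension
\[\widetilde\E=(\E\times_\Ga\E)\rtimes\langle\epsilon\rangle,\]
where $\epsilon$ is an involution that interchanges the two factors and maps to $1\in\Ga$.
It has the section $(s_1,s_2)$ over $k$.
It also has the section over $k_\infty$ that sends the complex conjugation $c$
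to the involution $(s_1(c),s_1(c))\,\epsilon$.
Let $\tilde t$ be a section over $k$ provided by Corollary \ref{c:RA+}.
The composite of $\tilde t$ with the projection onto $\langle\epsilon\rangle$
is nontrivial on $c$ and trivial on $\Ga_v$ for $v\in S$.
So it defines a quadratic field extension $k'/k$ in which the places of $S$ split.

On $\Ga_{k'}$ we have $\tilde t=(t,t')$ for two sections $t,t'$ of $\E$.
Let $\xi$ be the class of $t$.
Let $v\in S$. Over $\Ga_v$, the sections $t$ and $t'$ are equivalent to $s_i$ and $s_j$
respectively, where $\{i,j\}=\{1,2\}$.
Choose $\sigma\in\Ga\smallsetminus\Ga_{k'}$ and write $\tilde t(\sigma)=(x,y)\,\epsilon$. Then
\[t(\sigma g\sigma^{-1})=x\,t'(g)\,x^{-1}\qquad\text{for } g\in\Ga_{k'}.\]
Since $x\in F\cdot s_j(\sigma)$, the section $t$ is equivalent to $s_j$ over $\sigma\Ga_v\sigma^{-1}$.
The groups $\Ga_v$ and $\sigma\Ga_v\sigma^{-1}$ are decomposition groups
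of the two places of $k'$ above $v$, which proves the lemma.
\end{proof}

The fields over which we need to patch have no real places in general.
Weil restriction allows us to keep using the real place of $k$.

\begin{theorem}\label{t:patch}
Assume {\rm(RA)}. Let $K/k$ be a finite extension, let $\FF$ be a finite $K$-group,
let $\xi_1,\dots,\xi_r\in\Ho^1(K,\FF)$, and let $S$ be a finite set of finite places of $K$.
There exist a compositum $k'$ of $r-1$ quadratic extensions of $k$
and a class $\xi\in\Ho^1(Kk',\FF)$ with the following property.
Every $v\in S$ splits completely in $Kk'$, and for every $i$
there is a place $w$ of $Kk'$ above $v$ with $\xi_w=(\xi_i)_v$.
\end{theorem}

\begin{proof}
Let $r=2$. Let $S_0$ be a finite set of finite places of $k$
containing the places below $S$ and an inert place for each quadratic extension of $k$ inside $K$.
Apply Lemma \ref{l:two} to $\mathrm{R}_{K/k}\FF$ and $S_0$.
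The resulting field $k'$ is not contained in $K$, so $K\otimes_kk'=Kk'$.
The assertion follows from the bijections
$\Ho^1(l,\mathrm{R}_{K/k}\FF)=\Ho^1(K\otimes_kl,\FF)$,
which are functorial in the field $l\supseteq k$.

For $r>2$, let $k''$ and $\xi''$ be obtained from $\xi_1,\dots,\xi_{r-1}$ by induction.
Apply the case $r=2$ over $Kk''$ to the class $\xi''$, the restriction of $\xi_r$,
and the set of places above $S$.
\end{proof}

\section{The absolute Galois group of $k^\ab$}
\label{s:Shaf}

\subsec{}
Put $\Pi=\Gal(\kbar/k^\ab)$.
A finite embedding problem for $\Pi$ consists of surjections $\varphi\colon\Pi\to D$ and $E\to D$,
where $E$ is finite. Its {\em kernel} is $F=\ker[E\to D]$.
A {\em solution} is a lift $\Pi\to E$ of $\varphi$, and it is {\em proper} if it is surjective.
We recall three facts.
\begin{enumerate}
\item[(a)] The group $\Pi$ is projective, that is, every finite embedding problem has a solution;
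see \cite[Section II.3.3]{Serre}.
\item[(b)] The field $k^\ab$ is Hilbertian, and over a Hilbertian field
every finite split embedding problem with abelian kernel has a proper solution;
see \cite[Chapter 16]{FJ}.
\item[(c)] A countably generated profinite group is free of countable rank
if every finite embedding problem for it has a proper solution;
see \cite{Iwasawa} or \cite[Section 24.8]{FJ}.
\end{enumerate}
It is a well-known consequence of (a) and (b) that
every finite embedding problem for $\Pi$ with solvable kernel has a proper solution.
Indeed, by induction we may assume that $F$ is abelian.
If $H$ is the image of a solution, then a proper solution for $F\rtimes H\to H$
yields one for $E\to D$.

We also use a theorem of Fein, Kantor, and Schacher \cite{FKS}:
a finite group acting transitively on a set with more than one element
contains an element of prime power order without fixed points.
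Equivalently, a subgroup of a finite group $F$ that meets
every conjugacy class of elements of prime power order is equal to $F$.

\subsec{\it Proof of Theorem \ref{t:A}(i).}
By (c), we must find a proper solution of an arbitrary finite embedding problem
$\varphi\colon\Pi\to D$, $E\to D$.
By induction on $\#F$, we may assume that $F$ is a minimal normal subgroup of $E$.
The abelian case being known, we may assume that $F$ is perfect.

Let $\ell$ be a prime dividing $\#F$, and let $F_\ell$ be a Sylow $\ell$-subgroup of $F$.
By the Frattini argument, the normalizer of $F_\ell$ in $E$ maps onto $D$.
By (a), there is a solution whose image $H$ normalizes $F_\ell$.
The embedding problem $F_\ell H\to F_\ell H/F_\ell$ has solvable kernel, so it has a proper solution.
We obtain a solution $\psi_\ell\colon\Pi\to E$ of the original problem
whose image contains $F_\ell$.

There is a finite extension $K/k$ inside $k^\ab$ such that $\varphi$ and all the $\psi_\ell$
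extend to homomorphisms on $\Ga_K$, with each $\psi_\ell$ still lifting $\varphi$.
The $\psi_\ell$ are then sections of $E\times_D\Ga_K$.
Using one of them as a base point, we regard them as classes $\xi_\ell\in\Ho^1(K,\FF)$.
By the Chebotarev density theorem, there is a finite set $S$ of finite places of $K$
such that, for each $\ell$ and each $g\in F_\ell$, the image under $\psi_\ell$
of a decomposition group at some place of $S$ contains $g$.

Apply Theorem \ref{t:patch} to the classes $\xi_\ell$ and the set $S$.
We obtain a field $K'=Kk'\subset k^\ab$ and a homomorphism $\psi\colon\Ga_{K'}\to E$ lifting $\varphi$.
Its image $E'$ contains an $E$-conjugate of every element of every $F_\ell$.
Since $\Pi\subseteq\Ga_{K'}$, the group $E'$ maps onto $D$, and so $E=FE'$.
It follows that $E'$ contains an $F$-conjugate of every element of $F$ of prime power order.
By the theorem of Fein, Kantor, and Schacher, $E'\supseteq F$.

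Finally, $k^\ab/K'$ is abelian, so $\psi(\Pi)$ contains $[E',E']\supseteq[F,F]=F$.
As $\psi(\Pi)$ also maps onto $D$, the solution $\psi|_\Pi$ is proper. \qed

\subsec{\it Proof of Theorem \ref{t:A}(ii).}
Elements $g_1,\dots,g_r$ of a finite group $G$ generate it {\em invariably}
if no proper subgroup contains a conjugate of each of them.
By a theorem of Jordan, the list of all elements of $G$ has this property.
A finite simple group is invariably generated by two elements; see \cite{GM} and \cite{KLS}.

Given such $g_1,\dots,g_r$, choose surjections $\xi_i\colon\Ga\to\langle g_i\rangle$
and places $v_i$ at which $\xi_i$ is unramified with Frobenius element $g_i$.
Theorem \ref{t:patch}, applied to the constant $k$-group $G$,
gives a compositum $k'$ of $r-1$ quadratic extensions of $k$
and a homomorphism $\Ga_{k'}\to G$ whose image contains a conjugate of each $g_i$.
This homomorphism is surjective. \qed

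\section{Prescribing a local point at a finite place}
\label{s:finite}

From now on we do not assume (RA), and $k$ is an arbitrary number field.
This section and the next are devoted to the following statement.

\begin{proposition}\label{p:step}
Let $(s_u)$ be a Brauer--Manin family for an extension $\E$,
let $S$ be a finite set of places, and let $v\in S$.
There exist a covering $\E'\to\E$ with solvable kernel
and a Brauer--Manin family $(s'_u)$ for $\E'$ such that:
\begin{enumerate}
\item[\rm(i)] for each $u\in S$, the image of $s'_u$ in $\E$ is equivalent to $s_u$;
\item[\rm(ii)] the image in $\E$ of any section of $\E'$ over $k_v$ is equivalent to $s_v$.
\end{enumerate}
\end{proposition}

There is nothing to prove for complex $v$. In this section $v$ is finite.

\subsec{The covering}
Choose $\Nm$ as in Subsection \ref{ss:level}, so small that the open subgroup
$\Hm=\Nm\cdot s_v(\Ga_v)$ meets $F$ trivially.
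We use the notation $L$, $E$, $s_0$ of Subsection \ref{ss:level}
and the notation $k_1$, $\Om$, $\ov\Om$ of Subsection \ref{ss:data}.
Note that $k_1\subseteq L$ and that $\Nm$ acts trivially on $\Om$.
Let $w$ and $v_1$ be the places of $L$ and $k_1$ below the chosen place of $\kbar$ over $v$.
Fix a prime
\[p>\max(\#E,\ q_w+1).\]
Let $T\supseteq S$ be a finite set of places as in \ref{ss:dict}(e)
that contains the infinite places, the places dividing $p\cdot\#F$, and the places ramified in $L$.

Every ray class of $L$ contains infinitely many primes of absolute degree one.
By this fact and weak approximation, there is an element $b\in L^\times$ such that:
\begin{itemize}
\item the divisor of $b$ is $w+w_0$, where $w_0$ is a prime of absolute degree one
whose restriction $u_0$ to $k$ is not in $T$;
\item $b$ is as close to $1$ as we wish at all finite places above $T$ other than $w$.
\end{itemize}
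The place $u_0$ splits completely in $L$.
We may assume that the chosen place of $\kbar$ over $u_0$ lies above $w_0$.
Since $b$ is close to $1$ at the places above $p$, we have
\[q_w\,q_{u_0}=|N_{L/\Q}\,b|\equiv\pm1\pmod p.\]
As $1<q_w<p-1$, it follows that $q_{u_0}\not\equiv1\pmod p$.
Hence every unit of $k_{u_0}$ is a $p$-th power.

Put $a=N_{L/k_1}b$ and $T'=T\cup\{u_0\}$, and let $u_1$ be the place of $k_1$ below $w_0$.
Then:
\begin{itemize}
\item the valuation of $a$ at $v_1$ is prime to $p$;
\item $a$ is a local $p$-th power at every place of $k_1$ above $T'$ other than $v_1$ and $u_1$;
\item $a$ is a unit at every place of $k_1$ not above $T'$.
\end{itemize}
Let $\E'\to\E$ be the covering of Construction \ref{c:main} for these data and a large $e$.
Then assertion (ii) of Proposition \ref{p:step} holds by Proposition \ref{p:force}.

\subsec{The local sections}
We replace $s_{u_0}$ by the restriction of $s_0$ to $\Ga_{u_0}$.
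By the choice of $T$, the family $(s_u)$ remains a Brauer--Manin family.
For $u\in T'$ put
\[J_u=\{\Hm\}\ \text{ if } u\in\{v,u_0\},\qquad J_u=\varnothing\ \text{ otherwise}.\]
By the second property of $a$, the set $J_u$ is admissible for $s_u$.
We put $s'_u=s_u^{J_u}$. Then assertion (i) holds.

Let $L'$ be obtained from $L$ by adjoining $\mu_p$ and the $p$-th roots
of all conjugates of $a$ over $k$.
This is a Galois extension of $k$, unramified outside $T'$,
and $\theta$ vanishes on $\Ga_{L'}$.
The kernel $\Nm'$ of the natural homomorphism
\[\E'\to E\times W'\times\Gal(L'/k)\]
maps isomorphically onto $\Ga_{L'}$.
By Subsection \ref{ss:level}, the extension $\E'$ has a section over $k_u$ for each $u\notin T'$.
We let $s'_u$ be any such section.

It remains to prove that
\begin{equation}\label{e:sum}
\sum_u\inv_u (s'_u)^*\beta'=0\qquad\text{for all }\beta'\in\Br_\nr\E'.
\end{equation}
This is a torsion group, so we may assume that the order of $\beta'$ is a power of a prime $\ell$.

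\subsec{The case $\ell\ne p$}
The kernel $P$ of $\E'\to\E$ is a $p$-group.
By the Hochschild--Serre spectral sequence, $\beta'$ is the inflation
of an $\ell$-primary class $\beta\in\Ho^2(\E,\kbar^\times)$.
We claim that $\beta\in\Br_\nr\E$.

Let $s$ be a section of $\E$ over a finitely generated field $K/k$.
The pullback of $\E'$ along $s$ is an extension of $\Ga_K$ by $P$.
It splits over a Sylow pro-$\ell$ subgroup of $\Ga_K$,
and hence over $\Ga_{K'}$ for some finite extension $K'/K$ of degree prime to $\ell$.
Therefore $s^*\beta$ becomes unramified over $K'$.
Taking the corestriction, we see that $s^*\beta$ is unramified, which proves the claim.

The image of $(s'_u)$ in $\E$ agrees with $(s_u)$ at the places of $T$,
so it is a Brauer--Manin family. This gives \eqref{e:sum}.

\subsec{The case $\ell=p$}
Choose a subset $J_0\subseteq\Om$ with exactly one point in each fibre.
It is admissible for $s_0$, and so $s'_0=s_0^{J_0}$ is a section of $\E'$ over $L$.
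We claim that for every place $w'$ of $L$, lying over a place $u$ of $k$,
\begin{equation}\label{e:compare}
(s'_u)^*\beta'=(s'_0)^*\beta'\quad\text{in }\Br L_{w'}.
\end{equation}

Suppose first that $u\notin T'$.
The section $s'_0$ makes the kernel of $\E'\to\Ga$ into a finite $L$-group of order $\#F\cdot\#P$.
By construction $s'_0(\Ga_{L'})=\Nm'$, so this $L$-group splits over $L'$.
Thus \eqref{e:compare} follows from Theorem \ref{t:LA}.

Suppose now that $u\in T'$.
Conjugating $s'_u$ by a suitable element of $\E'$,
we may assume that the chosen place of $\kbar$ over $u$ lies above $w'$.
By Lemma \ref{l:sJ}(iii), the section $s'_u$ then still has the form $s_u^{J_u}$,
where now $s_u$ is a conjugate of the original section and $J_u$ has at most one element.
Put
\[Z=\{\sigma\in\Ga_u\cap\Ga_L\mid s_u(\sigma)=s_0(\sigma)\}.\]
Since $\Nm$ commutes with $F$, this is the kernel of a homomorphism $\Ga_u\cap\Ga_L\to F$.
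Its index in $\Ga_u\cap\Ga_L$ is therefore prime to $p$.
The group $F$ is transitive on each fibre, so $fJ_u\subseteq J_0$ for some $f\in F$,
and $f$ commutes with $s_0(Z)$.
By Lemma \ref{l:sJ}, the following sections over $Z$ are equivalent:
\[s'_u=s_0^{J_u},\qquad s_0^{fJ_u},\qquad s_0^{J_0}=s'_0.\]
Hence \eqref{e:compare} holds over an extension of $L_{w'}$ of degree prime to $p$.
Since $\beta'$ is $p$-primary, it holds over $L_{w'}$.

Summing the invariants in \eqref{e:compare} and using the reciprocity law for $L$, we obtain
\[[L:k]\cdot\sum_u\inv_u(s'_u)^*\beta'=\sum_{w'}\inv_{w'}(s'_0)^*\beta'=0.\]
Since $p\nmid[L:k]$, this gives \eqref{e:sum},
and Proposition \ref{p:step} is proved for finite $v$.

\section{Prescribing a local point at a real place}
\label{s:real}

\subsec{The covering}
Let now $v$ be real, and write $\Ga_v=\{1,c\}$.
Let $c_1,\dots,c_r\in\E$ be the involutions over $c$ that are not $F$-conjugate to $s_v(c)$.
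We may assume that $r\ge1$.
Choose $\Nm$ as in Subsection \ref{ss:level} with $L$ totally imaginary.
The open subgroups $\Hm_i=\Nm\cdot\langle c_i\rangle$ meet $F$ trivially
and have a common image $\Ga_{k_1}$ in $\Ga$. Put
\[\Om=\coprod_{i=1}^r\E/\Hm_i,\qquad\ov\Om=\Ga/\Ga_{k_1},\qquad
\Om_0=\coprod_{i=1}^rF\Hm_i/\Hm_i\subseteq\Om.\]
The only element of $\Hm_i$ over $c$ is $c_i$.
Therefore an involution over $c$ has a fixed point in $\Om_0$
if and only if it is not $F$-conjugate to $s_v(c)$.

Let $T\supseteq S$ be as in \ref{ss:dict}(e).
By the Chebotarev density theorem, there is a finite place $u_0\notin T$, unramified in $L$,
such that, for a suitable place of $\kbar$ above it, the Frobenius element in $\Gal(L/k)$
is the image of $c$.
We replace $s_{u_0}$ by the section defined by the lift of this Frobenius element
to the image of $s_v(c)$ in $E$.
The family $(s_u)$ remains a Brauer--Manin family.
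The groups $\Ga_v$ and $\Ga_{u_0}$ lie in $\Ga_{k_1}$,
and they define places $v_1$ and $u_1$ of $k_1$ of degree one over $v$ and $u_0$.
Let $Q$ be the quaternion algebra over $k_1$ ramified exactly at $v_1$ and $u_1$.

Let $\E'\to\E$ be the covering with kernel $\Map(\Om,\mu_2)$ whose class is the image of $Q$ under
\[\Ho^2(k_1,\mu_2)=\Ho^2\big(\Ga,\Map(\ov\Om,\mu_2)\big)\longrightarrow
\Ho^2\big(\E,\Map(\Om,\mu_2)\big).\]
A section $s$ of $\E$ over a field $K$ makes $\Om$ into a $\Ga_K$-set over $\ov\Om$.
This set corresponds to an \'etale algebra $\Am_s$ over $K\otimes_kk_1$. By Shapiro's lemma,
\begin{equation}\label{e:split}
s\text{ lifts to }\E'\quad\Longleftrightarrow\quad Q\text{ splits over }\Am_s.
\end{equation}

For a section $s$ over $k_v$ or $k_{u_0}$, the factors of $\Am_s$
above $v_1$ or $u_1$ correspond to the orbits of $s$ in $\Om_0$.
If a section $s$ over $k_v$ is not equivalent to $s_v$,
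then $\Am_s$ has a factor $\R$ above $v_1$, and $s$ does not lift.
This proves assertion (ii) of Proposition \ref{p:step}.
On the other hand, all orbits of $s_v$ and of $s_{u_0}$ in $\Om_0$ have two elements,
and $Q$ is split at the places other than $v_1$ and $u_1$.
Hence $Q$ splits over $\Am_{s_u}$ for every place $u$.

\subsec{}
Let $X$ and $X'$ be homogeneous spaces with extensions $\E$ and $\E'$.
The $\E$-set $\Om$ defines a finite \'etale cover $Y\to X$, and $Y$ is a $k_1$-scheme.
Let $\mathcal C$ be the conic over $k_1$ attached to $Q$, and put
\[V=\mathrm{R}_{Y/X}(\mathcal C\times_{k_1}Y).\]
The morphism $V\to X$ is smooth and projective,
and its geometric fibres are products of projective lines.
The fibre over a $K$-point with section $s$ has a $K$-point if and only if $Q$ splits over $\Am_s$.

\begin{lemma}\label{l:conic}
The map $\Br_\nr X\to\Br_\nr V$ is surjective.
\end{lemma}

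\begin{proof}
The generic fibre $V_\eta$ of $V\to X$ has trivial geometric Brauer group,
and its geometric Picard group is a permutation module.
Hence $\Br k(X)\to\Br V_\eta$ is surjective,
and any element of $\Br_\nr V$ comes from some $\beta\in\Br k(X)$.

Let $A$ be the local ring of a prime divisor on a smooth compactification of $X$,
and let $A'$ be its integral closure in the algebra of rational functions on $Y$.
Then $A'$ is finite and flat over $A$, and it is a $k_1$-algebra.
The scheme $\mathrm{R}_{A'/A}(\mathcal C\times_{k_1}A')$ is a smooth model of $V_\eta$ over $A$.
Its geometric special fibre is a product of jet spaces of the projective line, so it is connected.
Thus the valuation of $A$ extends to $k(V)$ with ramification index one,
and the residue field of $A$ is algebraically closed in the new residue field.
Since $\beta$ is unramified in $k(V)$, its residue at $A$ vanishes.
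Therefore $\beta\in\Br_\nr X$.
\end{proof}

\subsec{\it End of the proof of Proposition \ref{p:step}.}
By \eqref{e:split}, the section of $\E$ over $k(V)$ given by $V\to X$ lifts to $\E'$.
By \ref{ss:dict}(a), such a lift comes from a morphism $g\colon V^0\to X'$,
where $V^0\subseteq V$ is a dense open subset.
On fundamental groups, the composite of $g_*$ with $\E'\to\E$
is, up to conjugation by $F$, the map induced by $V^0\to X$.

For each place $u$, the variety $V$ has a $k_u$-point $z_u$
lying over the $\SL_n(k_u)$-orbit in $X(k_u)$ that corresponds to $s_u$.
This orbit is open and $V$ is smooth, so we may take $z_u\in V^0(k_u)$.
Let $s'_u$ be a section attached to $g(z_u)$.
Its image in $\E$ is equivalent to $s_u$, which gives assertion (i).

Let $\beta'\in\Br_\nr\E'$. Then $g^*\beta'\in\Br_\nr V$,
and by Lemma \ref{l:conic} it is the image of some $\beta\in\Br_\nr X$.
We obtain $(s'_u)^*\beta'=s_u^*\beta$ for all $u$.
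Hence $(s'_u)$ is a Brauer--Manin family. \qed

\subsec{\it Proof of Theorem \ref{t:C}.}
Let $\E$ be the extension of $X$, and let $s_u$ be a section attached to $x_u$.
Apply Proposition \ref{p:step} successively to each $v\in S$.
We obtain a covering $\E'\to\E$ with solvable kernel such that $\E'$ has a Brauer--Manin family,
and such that for every $v\in S$ all sections of $\E'$ over $k_v$ map to the class of $s_v$.
Let $X'$ be a homogeneous space with extension $\E'$. Then $(X')^\BM\ne\varnothing$.

A $k$-point of $X'$ gives a section of $\E'$ over $k$, and hence a section of $\E$ over $k$.
The latter comes from a point $x\in X(k)$ that lies in the $\SL_n(k_v)$-orbit of $x_v$
for every $v\in S$.
By weak approximation for $\SL_n$, the family $(x_v)_{v\in S}$
lies in the closure of $\SL_n(k)\cdot x$. \qed

\subsec{\it Proof of Theorem \ref{t:B}.}
Clearly (WA) implies (HP), and the converse follows from Theorem \ref{t:C}.
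For the last assertion we recall the usual argument.
Let $G$ be a finite group and $X=\SL_n/G$.
By \ref{ss:dict}(e), the set $X^\BM$ contains every family
that agrees with the base point at the places of some finite set $T$.
So (WA) gives a homomorphism $\Ga\to G$ with prescribed Frobenius classes
at finitely many places outside $T$.
If we prescribe all conjugacy classes of $G$, then it is surjective by Jordan's theorem. \qed

\section{Examples}
\label{s:ex}

\subsec{}
Assume (RA). Let $G$ be a finite group, let $\tau\in G$ be an involution,
and let $H\subseteq G$ be a subgroup that is a Galois group over $k$.
Apply Corollary \ref{c:RA+} to $\E=G\times\Ga$, to a surjection $\Ga\to H$,
and to a set of places whose Frobenius elements represent all conjugacy classes of $H$.
We obtain a homomorphism $\Ga\to G$ whose image contains
a conjugate of $\tau$ and a conjugate of every element of $H$.

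We use this to prove Theorem \ref{t:A}(iii).
Let $G=\PSL_2(\Fq_q)$ with $q=\ell^f\equiv3\pmod4$, where $\ell$ is prime; then $f$ is odd.
Let $H$ be a Borel subgroup.
It is a split extension of a cyclic group by an abelian group, so it is a Galois group over $k$.
We obtain a subgroup $G'\subseteq G$ that is a Galois group over $k$
and contains elements of orders $2$, $\ell$, and $(q-1)/2$.
By Dickson's classification \cite[II.8.27]{Huppert},
a proper subgroup of $G$ of order divisible by $\ell$ either lies in a Borel subgroup
or is isomorphic to $\PSL_2(\Fq_{\ell^d})$ for a proper divisor $d$ of $f$.
In the first case it has odd order.
In the second case the orders of its elements are at most $\ell^d<(q-1)/2$.
Hence $G'=G$, as required.

\subsec{}
The following unconditional example shows what changes when the $2$-group of
\cite[Theorem 4.1]{HLL} is replaced by a cyclic group of odd prime order.

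Let $G$ be a finite group, and let $g\in G$ have odd prime order $p$.
Choose a prime $\ell$ with $\ell\equiv1\pmod p$ and $\ell\not\equiv1\pmod{p^2}$,
and let $\chi\colon\Ga_\Q\to\Z/p$ be a character of conductor $\ell$. Put
\[E=\big\{(m,x)\in\Map(G,\Z/p^2)\rtimes G\ \big|\ m\text{ is constant modulo }p\big\}.\]
The value of $m$ modulo $p$ gives a surjection $E\to\Z/p$,
whose kernel is the wreath product $F=(\Z/p)\wr G$.
Let $m_0$ take the value $1-p$ at one point of each $\langle g\rangle$-orbit in $G$,
and the value $1$ elsewhere.
Then $(m_0,g)$ has order $p$, so the surjection splits.
Through $\chi$, the group $F$ becomes a finite $\Q$-group $\FF$ split by a cyclic field of degree $p$.

A class in $\Ho^1(\Q,\FF)$ is given by a lift $t\colon\Ga_\Q\to E$ of $\chi$.
Let $\psi\colon\Ga_\Q\to G$ be the projection of $t$.
We claim that $p$ divides the order of the image of $\psi$.
Otherwise $\psi$ is trivial over an extension $K/\Q_\ell$ of degree prime to $p$.
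Any coordinate of $t|_{\Ga_K}$ is then a totally ramified character of order $p^2$.
This is impossible, because $p^2\nmid\ell^f-1$ when $p\nmid f$.

Since $\chi$ is trivial on complex conjugation,
every involution $\tau\in G$ defines a class in $\Ho^1(\R,\FF)$.
If this class comes from $\Q$, then the image of the corresponding $\psi$
has order divisible by $p$ and contains a conjugate of $\tau$.
Take $G=\PSL_2(\Fq_p)$ with $p\equiv3\pmod4$ and $p\ge7$.
The proper subgroups of $G$ of order divisible by $p$ have odd order, so $\psi$ is surjective.
Thus every rational class with this real localization defines a nonsolvable extension of $\Q$.
The smallest instance is $p=7$, $\ell=29$, and $F=(\Z/7)\wr\PSL_2(\Fq_7)$.

\end{document}
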